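\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\Db}{\mathcal Db}\newcommand{\THom}{\mathcal{TH}om}
\newcommand{\wt}{\overset{\mathrm w}{\otimes}}
\newcommand{\md}{\mathrm{mod}}\newcommand{\rd}{\mathrm{rd}}
\DeclareMathOperator{\CC}{CC}\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\ind}{ind}
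\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\re}{Re}

\begin{document}
\title[An index theorem with growth conditions]{An index theorem for holonomic $\cD$-modules with moderate growth and rapid decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the index of the solutions with moderate growth, or with rapid decay, of an arbitrary holonomic $\cD$-module on a smooth complex projective variety. It is the intersection number of two Lagrangian cycles. One is the non-conic spectral cycle provided by twistor $\cD$-modules, and the other depends only on the growth condition. This gives the index of any algebraic holonomic system on the smooth functions and on the distributions of a compact real form, and on the Schwartz spaces of $\R^n$. We also prove that the tempered solutions of a holonomic module over the Weyl algebra have Gaussian decay in phase space away from the spectral cycle.
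\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$ and let $\cM$ be a holonomic $\cD_X$-module. For a complex $\mathcal F$ of $\cD_X$-modules, the \emph{index} $\chi(\cM,\mathcal F)$ is the Euler characteristic of the complex of global solutions $\RHom_{\cD_X}(\cM,\mathcal F)$.

An $\R$-constructible complex $F$ on $X$ defines three such complexes \cite{KS96}:
\[
R\mathcal Hom(F,\cO_X),\qquad \THom(F,\cO_X),\qquad F\wt\cO_X .
\]
They correspond to arbitrary growth, moderate growth and rapid decay. For the constant sheaf on a real form of $X$ they are, up to shift and orientation, the hyperfunctions, the distributions and the smooth functions. On small sectors around a hypersurface, the last two conditions lead to the moderate and rapid-decay nearby cycles of C.\,Sabbah \cite{Sab26}; see also \cite{HH25}.

For arbitrary growth, Kashiwara's index theorem \cite{Kas85} computes the index from the characteristic cycles $\CC(\cM)$ and $\CC(F)$. If $\cM$ is regular, the other two cases reduce to this one. If $\cM$ is irregular, the solution spaces are still finite dimensional \cite{DK16,Mor13}, but $\CC(\cM)$ does not determine the index. For instance, the modules on $\PP^1$ generated by $e^{cx}$, with $c\neq0$, all have the same characteristic cycle. Their index on the distributions of $\PP^1(\R)$ is that of $\partial_x-c$ on $\cS'(\R)$. It is $1$ if $c\in i\R$ and $0$ otherwise.

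We show that an index theorem holds for all $\cM$ and all $F$, provided that both cycles are replaced with non-conic ones.

\subsubsection*{The spectral cycle}
By a theorem of T.\,Mochizuki \cite[Th.\,19.4.1]{Moc11}, a simple holonomic $\cD_X$-module is the fibre at $\lambda=1$ of a polarizable $\sqrt{-1}\,\R$-wild pure twistor $\cD$-module of weight zero, unique up to isomorphism. The fibre at $\lambda=0$ is a coherent sheaf on $T^*X$. Summing the support cycles of these sheaves over the composition factors of $\cM$, we obtain an effective algebraic Lagrangian cycle $\Sigma(\cM)$ in $T^*X$. We call it the \emph{spectral cycle} of $\cM$.

If $\cM$ underlies a pure Hodge module, then $\Sigma(\cM)=\CC(\cM)$. If $\cM$ is generated by $e^\varphi$, then $\Sigma(\cM)$ is the graph of $d\varphi$ away from the poles of $\varphi$.

\subsubsection*{The index theorem}
Fix a real analytic Riemannian metric on $X$. For $N\in\R$, let $\Phi_N$ be the diffeomorphism of $T^*X$ that moves $(x,\xi)$ along the geodesic flow for the time $-N/(1+|\xi|^2)$. Thus $N\mapsto\Phi_{-N}$ is the Hamiltonian flow of $\frac12\log(1+|\xi|^2)$. The exponent $a$ denotes the image under $\xi\mapsto-\xi$. Orientations are fixed in Section~\ref{ss:conv}.

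\begin{theorem}\label{th:index}
There is a constant $N_0$, depending only on $\cM$, with the following property. For every $\R$-constructible complex $F$ and every $N>N_0$,
\begin{align*}
\chi\bigl(\cM,\THom(F,\cO_X)\bigr)&=\Sigma(\cM)\cdot\Phi_N\bigl(\CC(F)\bigr),\\
\chi\bigl(\cM,F\wt\cO_X\bigr)&=\Sigma(\cM)\cdot\Phi_{-N}\bigl(\CC(F)^a\bigr),
\end{align*}
and in each line the supports of the two cycles have compact intersection.
\end{theorem}

\begin{corollary}\label{cor:real}
Let $X_\R\subset X$ be a compact, real analytic, totally real submanifold of dimension $n$. Let $\Lambda=(-1)^n\CC(\C_{X_\R})$ be its oriented conormal bundle. For $N>N_0$,
\[
\chi(\cM,\Db_{X_\R})=\Sigma(\cM)\cdot\Phi_N(\Lambda),\qquad
\chi(\cM,\mathcal C^\infty_{X_\R})=\Sigma(\cM)\cdot\Phi_{-N}(\Lambda).
\]
\end{corollary}

No ellipticity is assumed. By Fourier series, the case of the compact torus in $(\PP^1)^n$ gives the index of any holonomic system of recurrences with polynomial coefficients, on sequences over $\mathbb Z^n$ of polynomial growth or of rapid decay.

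\subsubsection*{Exponential weights}
A \emph{growth condition} is a pair $(U,\psi)$, where $U\subset X$ is open and subanalytic, and $\psi:U\to\R$ is real analytic with subanalytic graph in $X\times\PP^1(\R)$. Let $\cO^{\md}_{U,\psi}$ be the Dolbeault complex whose coefficients are $e^\psi$ times a tempered distribution on $U$. Define $\cO^{\rd}_{U,\psi}$ in the same way, using smooth functions that are flat on $X\setminus U$. We write $\chi^{\md}(\cM;U,\psi)$ and $\chi^{\rd}(\cM;U,\psi)$ for the two indices. The weights $\psi=c|f|^{-r}$ on sectors, with $r$ rational, are the exponential refinements suggested in \cite[\S1]{Sab26}.

A \emph{defining function} of $U$ is a bounded subanalytic $C^2$ function $\rho:U\to(0,\infty)$ such that $\{\rho\geq\delta\}$ is compact for every $\delta>0$. Choose one, and let $\Gamma_N\subset T^*U$ be the graph of $d\psi-N\,d\log\rho$.

\begin{theorem}\label{th:weights}
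For every growth condition $(U,\psi)$ and for $N\gg0$, the support of $\Sigma(\cM)$ meets $\Gamma_{N}$ and $\Gamma_{-N}$ in compact sets, and
\[
\chi^{\md}(\cM;U,\psi)=\Sigma(\cM)\cdot\Gamma_N,\qquad
\chi^{\rd}(\cM;U,\psi)=\Sigma(\cM)\cdot\Gamma_{-N}.
\]
\end{theorem}

\subsubsection*{The Weyl algebra}
We write the Weyl algebra of $\R^n$ as $A_n=\C\langle z,\partial_z\rangle$, with $z_j=(x_j-\partial_{x_j})/\sqrt2$ and $\partial_{z_j}=(x_j+\partial_{x_j})/\sqrt2$. A holonomic $A_n$-module $M$ is then a $\cD$-module on $\C^n_z$. Let $\Sigma(M)$ be the restriction to $T^*\C^n=\{(z,\zeta)\}$ of the spectral cycle of a holonomic extension of $M$ to $\PP^n$. It does not depend on the extension. Set
\[
\Lambda_N=\Bigl\{\zeta=\Bigl(1+\frac{N}{1+|z|^2}\Bigr)\bar z\Bigr\},
\]
so that $\Lambda_0$ is the real phase space.

\begin{corollary}\label{cor:weyl}
For $N\gg0$, the Euler characteristic of $\RHom_{A_n}(M,\cS'(\R^n))$ is $\Sigma(M)\cdot\Lambda_N$, and that of $\RHom_{A_n}(M,\cS(\R^n))$ is $\Sigma(M)\cdot\Lambda_{-N}$.
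\end{corollary}

The spectral cycle also controls individual solutions. Let $Bu$ be the Bargmann transform of $u\in\cS'(\R^n)$, and let $d(z)$ be the distance from $(z,\bar z)$ to the support of $\Sigma(M)$.

\begin{theorem}\label{th:gauss}
If $u$ is in the image of an $A_n$-linear map $M\to\cS'(\R^n)$, there are constants $C,c>0$ such that
\[
|Bu(z)|\,e^{-|z|^2/2}\leq C(1+|z|)^{C}e^{-c\,d(z)^2}\qquad(z\in\C^n).
\]
\end{theorem}

We deduce an analogue of H\"ormander's condition for hypoellipticity, in which $\Sigma(M)$ takes the place of the complex zeros of the symbol.

\begin{corollary}\label{cor:hypo}
Assume that the map $\zeta-\bar z$ from the support of $\Sigma(M)$ to $\C^n$ is proper. Then every solution of $M$ in $\cS'(\R^n)$ lies in $\cS(\R^n)$. Moreover, both indices are equal to $(-1)^n$ times the degree of this map on $\Sigma(M)$.
\end{corollary}

\subsubsection*{Earlier results}
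In dimension one, index formulas with growth conditions go back to B.\,Malgrange \cite{Mal74} and J.-P.\,Ramis \cite{Ram84}, and global regularity is studied in \cite{NR11}. Y.\,Laurent and Z.\,Mebkhout \cite{LM99} treat Gevrey series along a smooth hypersurface. K.\,Takeuchi \cite{Tak22} and K.\,Kudomi and K.\,Takeuchi \cite{KT25} attach non-conic cycles to exponentially twisted modules and to modules in quasi-normal form. They use them to compute Fourier transforms, characteristic cycles and de~Rham Euler characteristics. For meromorphic flat bundles, Mochizuki \cite{Moc26} uses spectral covers of harmonic bundles to prove boundedness theorems.

Three ideas used below are borrowed. Taking limits along $s\,d\log f$ comes from V.\,Ginsburg \cite{Gin86} and from W.\,Schmid and K.\,Vilonen \cite{SV96}. Encoding a weight by an additional variable is the method of \cite{DK16}. Deforming the real phase space by means of a weight is a technique of B.\,Helffer and J.\,Sj\"ostrand \cite{HS86}.

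The spectral cycle is defined here for algebraic modules only. For analytic modules we obtain a formula for the moderate index in terms of exponential factors (Section~\ref{ss:goodindex}), but we do not prove an intersection formula.

\subsubsection*{Open question}
Under the hypothesis of Corollary~\ref{cor:hypo}, do the groups $\mathrm{Ext}^i_{A_n}(M,\cS)$ and $\mathrm{Ext}^i_{A_n}(M,\cS')$ coincide for $i>0$ as well?

\subsubsection*{Organization of the paper}
Section~\ref{s:cycles} studies Lagrangian cycles at infinity. Its main point is a bound for the residue of the Liouville form along arcs, which yields the compactness assertions above. Section~\ref{s:spectral} lists the properties of the spectral cycle, and Section~\ref{s:sol} those of the solution complexes. Theorems~\ref{th:weights} and~\ref{th:index} are proved in Section~\ref{s:proofs}, and the results on the Weyl algebra in Section~\ref{s:weyl}. Appendix~\ref{app} computes the effect of localization on a mixed twistor $\cD$-module.

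\section{Lagrangian cycles and their intersections}\label{s:cycles}

\subsection{Orientations and arcs}\label{ss:conv}
We identify $T^*X$ with the real cotangent bundle by $\xi\mapsto\re\xi$, so that $dh$ corresponds to $2\partial h$. The Liouville form is $\alpha=\re(\xi\,dx)$. We orient $T^*X$ by $dx_1\cdots dx_{2n}\,d\xi_1\cdots d\xi_{2n}$ in real coordinates, which is $(-1)^n$ times the complex orientation. Algebraic cycles carry their complex orientation, graphs are oriented by the base, and $\CC(\C_X)$ is the zero section.

The intersection number of two closed $2n$-cycles is defined when their supports meet in a compact set. It is locally constant in a family whose intersection is proper over the parameter space. For the graphs of one-forms $\omega$ and $\omega'$, it is the total index $\ind(\omega-\omega')$ of the zeros of $\omega-\omega'$.

\emph{Definable} means globally subanalytic. We use freely curve selection, the \L ojasiewicz inequality, Hardt's triviality theorem, and the existence of definable $C^2$ partitions of unity and defining functions \cite{DM96}.

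An \emph{arc} is a germ at $t=0^+$ of a definable curve $\gamma(t)$. It is given by convergent Puiseux series. For a definable function $h$, let $\ord h$ be the leading exponent of $h\circ\gamma$. For an arc $\gamma=(x,\xi)$ in $T^*X$ we set
\[
o(\gamma)=-\ord(1+|\xi|),\qquad \res(\gamma)=\text{the coefficient of $dt/t$ in }\gamma^*\alpha .
\]
Bounded forms and differentials of definable functions have residue zero. If $s$ is bounded along the arc, the residue of $s\,d\log h$ is $s(0)\ord h$.

By definable choice, an arc in the closure of a definable set can be approximated within $t^m$, for any $m$, by an arc in the set. For large $m$, the two arcs have the same $o$, the same residue, and the same limits in the bounded coordinates. Hence \emph{an inequality between these quantities which holds on a definable set also holds on its closure}.

\subsection{The residue of the Liouville form}
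Let $\Sigma$ be an algebraic Lagrangian cycle in $T^*X$. Let $H$ be a hypersurface, possibly empty, defined by a section $f$ of a line bundle with a real analytic metric. We denote by $\cL=\cL(\Sigma,H)$ the cycle in $T^*X\times\C$ obtained as the closure of the image of $\Sigma|_{X\setminus H}\times\C$ under
\[
(x,\xi,s)\longmapsto\bigl(x,\ \xi+2s\,\partial\log\|f\|,\ s\bigr).
\]
In a trivialization, $2\partial\log\|f\|-df/f$ is a smooth form. So $\cL$ is locally the image of an algebraic cycle under a translation of the fibres, which is the identity for $s=0$. In particular, the slices $\cL_s$ are well-defined cycles in $T^*X$.

\begin{lemma}\label{lem:res}
The support of $\cL_s$ has points over $H$ for only finitely many $s$. There is a constant $C$ such that every arc $(\gamma,s)$ in the support of $\cL$, with $s$ bounded, satisfies
\[
|\res(\gamma)|\leq C\,(1+|s(0)|)\,o(\gamma).
\]
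\end{lemma}

\begin{proof}
We may work over an affine open set $X'$ on which $f$ is a function, with arcs such that $x(0)\in X'$. We may also replace $2\partial\log\|f\|$ with $df/f$, and assume that $\Sigma$ is irreducible.

Take the closure of $\cL$ in the fibrewise projective completion of $T^*X'\times\C$. Resolve it so that the preimage of $\{f=0\}\cup\{\xi=\infty\}$ is a normal crossing divisor $\bigcup E_k$. Away from this divisor, the holomorphic Liouville form pulls back to
\[
\beta=\beta_0+s\,df/f ,
\]
where $\beta_0$ is the pullback of the Liouville form of $\Sigma$. Since $\Sigma$ is Lagrangian, $\beta_0$ is closed. Let $2\pi i\,a_k$ be its period around $E_k$. Let $m_k$ and $n_k$ be the multiplicities of $E_k$ in $\{f=0\}$ and in $\{\xi=\infty\}$.

If $n_k=0$, then $m_k>0$ and $\beta$ is holomorphic at a general point of $E_k$. Integrating over small transversal circles gives $a_k+m_ks=0$ on $E_k$. This proves the first assertion.

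For the second one, we may assume that $f$ does not vanish on the arc. After replacing $t$ with a power, the arc extends to a holomorphic disc and lifts to the resolution. Let $i_k\geq0$ be its intersection multiplicity with $E_k$. Then $o(\gamma)=\sum n_ki_k$, and $\res(\gamma)$ is the real part of $\sum(a_k+m_ks(0))\,i_k$. The terms with $n_k=0$ vanish, and the bound follows.
\end{proof}

Taking $H=\varnothing$, we obtain a constant $C_\Sigma$ such that
\begin{equation}\label{eq:res}
|\res(\gamma)|\leq C_\Sigma\,o(\gamma)\quad\text{for every arc $\gamma$ in the support of $\Sigma$.}
\end{equation}

\subsection{The intersection number attached to a growth condition}
Let $(U,\psi)$ be a growth condition, with defining function $\rho$.

\begin{lemma}\label{lem:stable}
Let $\sigma$ be a positive, bounded, definable $C^2$ function on $U$. There is $N_1$ such that the intersection of the support of $\Sigma$ with the graph of
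\[
d\psi-N\,d\log\rho-s\,d\log\sigma
\]
is proper over the parameter set $\{N\geq N_1,\ s\geq0\}$.
\end{lemma}

\begin{proof}
There is $k$ such that $|d\psi|+|d\log\rho|+|d\log\sigma|=O(\rho^{-k})$. If properness fails, there is an arc of intersection points on which $N$ and $s$ are bounded and $\ord\rho>0$. On this arc, $o(\gamma)\leq k\ord\rho$ and $\res(\gamma)\leq-N_1\ord\rho$. This contradicts \eqref{eq:res} if $N_1>kC_\Sigma$.
\end{proof}

We can therefore define
\[
I(\Sigma;U,\psi)=\Sigma\cdot\Gamma_N\qquad(N\gg0).
\]
Taking for $\sigma$ a second defining function shows that this number does not depend on $\rho$. It is also defined for $\cL_0$, which satisfies \eqref{eq:res} by Lemma~\ref{lem:res}.

\begin{lemma}\label{lem:excision}
We have $I(\cL_0;U,\psi)=I(\Sigma;U\setminus H,\psi)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:stable} on $U\setminus H$, with defining function $\rho\|f\|$ and with $\sigma=\rho$. Choose a real number $s_0\geq N_1$ such that $\cL_{s_0}$ has no point over $H$.

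On an arc in $\Gamma_N$ we have $\res(\gamma)=-N\ord\rho$ and $o(\gamma)\leq k\ord\rho$, with $k$ independent of $N$. By Lemma~\ref{lem:res}, for $N\gg s_0$ the intersection of $\cL$ with $\Gamma_N\times\C$ is proper over the disc $|s|<s_0+1$. Hence $\cL_0\cdot\Gamma_N=\cL_{s_0}\cdot\Gamma_N$. The right-hand side is the intersection number, over $U\setminus H$, of $\Sigma$ with the graph of
\[
d\psi-s_0\,d\log(\rho\|f\|)-(N-s_0)\,d\log\rho .
\]
By Lemma~\ref{lem:stable}, it equals $I(\Sigma;U\setminus H,\psi)$.
\end{proof}

\subsection{A Poincar\'e--Hopf formula}
For a continuous definable function $h$ on a definable manifold $S$, set
\[
\nu(S,h)=\chi_c(\{h\leq A\})\qquad(A\gg0).
\]
By Hardt's theorem, the restriction maps between the groups $H^*_c(\{h\leq A\})$ are isomorphisms for large $A$. So $\nu(S,h)$ is well defined, and it is unchanged if a bounded continuous definable function is added to $h$. It satisfies inclusion--exclusion for finite definable open covers of $S$.

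\begin{lemma}\label{lem:PH}
Assume that $S$ has even dimension and that $h$ is $C^2$. Let $\rho$ be a defining function of $S$ and let $N>0$. Then $\omega=dh+N\,d\log\rho$ has a compact set of zeros, and $\ind(\omega)=\nu(S,h)$.
\end{lemma}

\begin{proof}
Choose $\delta_0$ such that $d\rho\neq0$ on $\{\rho\leq\delta_0\}$. Let $P\subset\{\rho\leq\delta_0\}$ be the set where $dh=\mu\,d\log\rho$ for some $\mu\in\R$. Along an arc in $P$ with $\rho\to0$, the Puiseux expansions show that $\mu$ tends to $0$ if $h$ is bounded, to $+\infty$ if $h\to-\infty$, and to $-\infty$ if $h\to+\infty$. By curve selection, we can choose first $A$ large and then $\delta$ small such that $\{h\geq A\}\subset\{\rho<\delta_0\}$ and
\[
\mu<-N\ \text{ on }P\cap\{h\geq A\},\qquad \mu>-N\ \text{ on }P\cap\{h\leq A,\ \rho\leq\delta\}.
\]
Then $P$ does not meet $\{h=A,\ \rho=\delta\}$. The set $K=\{h\leq A,\ \rho\geq\delta\}$ is a compact manifold with corners, and all zeros of $\omega$ lie in its interior.

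On the face $h=A$, the form $\omega$ is nowhere a non-positive multiple of $dh$. On the face $\rho=\delta$, it is nowhere a non-positive multiple of $d\rho$. At the corner it is a positive combination of the two. A partition of unity therefore gives a vector field $v$ on $K$, with the same zeros as $\omega$ and with $\omega(v)>0$ elsewhere, which enters $K$ through $\rho=\delta$ and leaves through $h=A$. The Poincar\'e--Hopf formula with boundary \cite{Pug68} gives
\[
\ind(\omega)=\chi(K)-\chi(K\cap\{\rho=\delta\})=\chi_c(\{h\leq A,\ \rho>\delta\}).
\]
For small $\delta$, the set $\{h\leq A,\ \rho\leq\delta\}$ is a product with $(0,\delta]$, so its $\chi_c$ is zero.
\end{proof}

\section{The spectral cycle}\label{s:spectral}

\subsection{Good meromorphic flat bundles}\label{ss:good}
Let $D$ be a simple normal crossing divisor in a complex manifold $Y$, and let $V$ be a meromorphic flat bundle with a good formal structure along $D$. We use the Hukuhara--Turrittin theorem in the following form \cite[Th.\,12.5]{Sab13}.

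The real blow-up of $Y$ along the components of $D$ is covered by relatively compact definable open sets whose traces $W$ on $Y\setminus D$ are simply connected and carry isomorphisms
\begin{equation}\label{eq:HT}
V|_W\simeq\textstyle\bigoplus_i(\cO_W,d+d\varphi_i).
\end{equation}
The matrix of \eqref{eq:HT} and its inverse have moderate growth along $D$. The \emph{exponents} $\varphi_i$ are branches of the exponential factors of the formal decomposition. They are holomorphic and definable, and they matter only modulo bounded functions. We call these sets $W$ \emph{small sectors}.

A one-form on $W$ is \emph{log-bounded} if its coefficients are bounded in a frame made of logarithmic forms and their conjugates.

\subsection{Mixed twistor $\cD$-modules}
Graded polarizable mixed twistor $\cD$-modules on $X$ form an abelian category \cite{Moc15}. An object $\cT$ has, as its covariant component, a holonomic module $\mathscr M$ over $\cR_X=\cO_{X\times\C_\lambda}\langle\lambda\Theta_X\rangle$ which is flat over $\C_\lambda$. The functors
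\[
\cM(\cT)=\mathscr M/(\lambda-1)\mathscr M\qquad\text{and}\qquad \mathscr M/\lambda\mathscr M
\]
are therefore exact. The second one gives a coherent $\mathrm{Sym}\,\Theta_X$-module. Its support in $T^*X$ is algebraic by Chow's theorem, has dimension at most $n$ by holonomicity, and is involutive by Gabber's theorem \cite{Gab81} applied to $\mathscr M/\lambda^2\mathscr M$. So its cycle $\Sigma(\cT)$ is Lagrangian, and it is additive in $\cT$.

We use the following results of Mochizuki.
\begin{enumerate}
\item[(T1)] Every $\cT$ is a finite iterated extension of pure objects with irreducible strict support. This follows from the definitions.
\item[(T2)] For a hypersurface $H$, there is a mixed twistor $\cD$-module $\cT[!H]$, supported in the support of $\cT$, with a morphism $\cT[!H]\to\cT$ which is an isomorphism on $X\setminus H$ \cite[\S11.2]{Moc15}.
\item[(T3)] Let $\cT$ be pure, with irreducible strict support $Z$. There are a hypersurface $H\not\supset Z$, a projective normal crossing compactification $(Y,D)$ of the smooth variety $Z^\circ=Z\setminus H$ with a morphism $e:Y\to X$, and a good wild harmonic bundle on $Z^\circ$ which induces $\cT$ on $X\setminus H$ \cite[\S19.1]{Moc11}. Moreover $\cM(\cT)(*H)=e_+V$, where $V$ is good and has the same exponential factors as the Higgs field, with the same multiplicities. This is the bundle $\mathcal{QE}^1$ of \cite[\S11.1]{Moc11}.
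\end{enumerate}

Let us make (T3) explicit. Enlarging $H$, we may assume that the spectral cycle $\sum m_kS_k$ of the Higgs field in $T^*Z^\circ$ has a support which is finite and \'etale over $Z^\circ$. Over $X\setminus H$, the cycle $\Sigma(\cT)$ is its preimage under $T^*X|_{Z^\circ}\to T^*Z^\circ$. Over a small sector $W$, each sheet $b$ of this cover is the graph of a holomorphic form $\theta_b$, and it has an exponent $\varphi_b$ such that
\begin{equation}\label{eq:sheets}
\theta_b-d\varphi_b\ \text{ is log-bounded.}
\end{equation}
The $\varphi_b$, counted with the multiplicities $m_k$, are the exponents of $V$ on $W$.

The next statement is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:loc}
Let $\cT$ be a mixed twistor $\cD$-module and let $H$ be a hypersurface.
\begin{enumerate}
\item We have $\Sigma(\cT[!H])=\cL(\Sigma(\cT),H)_0$.
\item Set $\cM'=\cM(\cT[!H])$. Locally on $X$, the modules $\cM'$, $\cM'(*H)$ and $\cM'(!H)$ have the same class in the Grothendieck group of holonomic $\cD$-modules.
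\end{enumerate}
\end{proposition}

\section{The solution complexes with growth conditions}\label{s:sol}

In this section, except in Lemma~\ref{lem:dual}, $X$ may be any complex manifold. Open sets $U$ are relatively compact, and constructible complexes have compact support.

\subsection{Functorial properties}
Set $\Sol^t(\cM;F)=\RHom_{\cD_X}(\cM,\THom(F,\cO_X))$. Let $e:Y\to X$ be projective, let $\cN$ be a good holonomic $\cD_Y$-module, and let $q:Y'\to X$ be smooth of relative dimension $d$. By \cite[Th.\,7.4.1, 7.4.6 and 7.4.12]{KS01} and adjunction,
\begin{align}
\Sol^t(e_+\cN;F)[\dim X]&\simeq\Sol^t(\cN;e^{-1}F)[\dim Y],\label{eq:push}\\
\Sol^t(q^*\cM;F')[2d]&\simeq\Sol^t(\cM;Rq_!F'),\label{eq:pull}\\
\Sol^t(\cM(!H);F)&\simeq\Sol^t(\cM;F_{X\setminus H}).\label{eq:shriek}
\end{align}

Write $\Db_U=\THom(\C_U,\Db_X)$. All derivatives of $\psi$ are continuous and definable, so they are multipliers of $\Db_U$. Hence $e^\psi\Db_U$ is stable under differentiation, and $\cO^{\md}_{U,\psi}$ is its Dolbeault complex. We set $\Sol^{\md}(\cM;U,\psi)=\RHom_{\cD_X}(\cM,\cO^{\md}_{U,\psi})$. The functor $\THom(\,\cdot\,,\Db_X)$ is exact on constructible sheaves. So these complexes fit into Mayer--Vietoris triangles, and $\chi^{\md}$ satisfies inclusion--exclusion in $U$.

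Let $\cE$ be the meromorphic flat bundle on $\PP^1$ generated by $e^{-\tau}$, and let $G\subset U\times\R\subset X\times\PP^1$ be the graph of $\psi$.

\begin{lemma}\label{lem:graph}
We have $\Sol^{\md}(\cM;U,\psi)\simeq\Sol^t(\cM\boxtimes\cE;\C_G)[2]$.
\end{lemma}

\begin{proof}
The sections of the soft sheaf $\THom(\C_G,\Db_{X\times\PP^1})$ are the tempered distributions on $U\times\C$ supported in $G$. The definable analytic diffeomorphism $(x,\tau)\mapsto(x,\tau-\psi(x))$ preserves temperedness. So the direct image of this sheaf on $X$ is
\[
\textstyle\bigoplus_{k,l\geq0}\ \partial_\tau^k\partial_{\bar\tau}^l\bigl(\Db_U\cdot\delta(\tau-\psi)\bigr).
\]
On it, the Koszul complex of $(\partial_\tau+1,\partial_{\bar\tau})$ has cohomology in degree $2$ only. Integration against $e^\tau$ in the variable $\tau$ identifies this cohomology with $e^\psi\Db_U$, and it commutes with the differential operators on $X$.
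\end{proof}

Consequently \eqref{eq:push} and \eqref{eq:shriek} extend to weights:
\begin{align}
\Sol^{\md}(e_+\cN;U,\psi)[\dim X]&\simeq\Sol^{\md}(\cN;e^{-1}U,\psi\circ e)[\dim Y],\label{eq:wpush}\\
\Sol^{\md}(\cM(!H);U,\psi)&\simeq\Sol^{\md}(\cM;U\setminus H,\psi).\label{eq:wshriek}
\end{align}
In particular, the last complex depends only on $\cM(*H)$.

\subsection{The index in terms of exponential factors}\label{ss:goodindex}

\begin{lemma}\label{lem:one}
The complex $\Sol^{\md}(\cO_X;U,\psi)$ has finite-dimensional cohomology, and its Euler characteristic is $\nu(U,-\psi)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:graph} and \eqref{eq:pull}, it is an even shift of $\Sol^t(\cE;R\psi_!\C_U)$. The complex $R\psi_!\C_U$ is an iterated extension of shifts of sheaves $\C_J$, where $J\subset\R$ is a point or an open interval. It is thus enough to show that $\Sol^t(\cE;\C_J)$ is finite dimensional, with Euler characteristic $\chi_c(J\cap[-A,\infty))$ for $A\gg0$.

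For a point, both numbers are $1$. For an interval, $\Sol^t(\cE;\C_J)[1]$ is the operator $\partial_\tau+1$ acting on tempered distributions on $J$ \cite[Th.\,5.10]{KS96}. This operator is surjective, because it is bijective on $\cS'(\R)$. Its kernel is $\C e^{-\tau}$ if $J$ is bounded below, and is zero otherwise. Both numbers are $-1$ in the first case and $0$ in the second.
\end{proof}

\begin{proposition}\label{prop:sector}
In the setting of Section~\ref{ss:good}, let $U$ be contained in a small sector. Then $\Sol^{\md}(V;U,\psi)$ has finite-dimensional cohomology, and
\[
\chi^{\md}(V;U,\psi)=\textstyle\sum_i\nu(U,\re\varphi_i-\psi).
\]
\end{proposition}

\begin{proof}
The entries of \eqref{eq:HT} and of its inverse are multipliers of $\Db_U$. So we may assume that $V=(\cO,d+d\varphi)$. The functions $e^{\pm i\,\mathrm{Im}\,\varphi}$ are also multipliers. Multiplication by $e^{-\varphi}$ then identifies $\Sol^{\md}(V;U,\psi)$ with $\Sol^{\md}(\cO;U,\psi-\re\varphi)$, and Lemma~\ref{lem:one} applies.
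\end{proof}

By inclusion--exclusion, the moderate index of $V$ on any $U\subset Y\setminus D$ depends neither on the monodromy nor on the Stokes data.

We also recover the finiteness theorem of \cite{DK16,Mor13}: \emph{$\Sol^{\md}(\cM;U,\psi)$ is finite dimensional for every holonomic $\cM$.} Indeed, the question is local by Mayer--Vietoris. Induction on the dimension of the support, together with \eqref{eq:wshriek}, \eqref{eq:wpush} and the theorem of Kedlaya and Mochizuki \cite{Ked11,Moc11}, reduces it to Proposition~\ref{prop:sector}.

\subsection{Duality}

\begin{lemma}\label{lem:dual}
If $X$ is projective, then $\chi^{\rd}(\cM;U,\psi)$ is defined and equals $\chi^{\md}(\cM^\vee;U,-\psi)$, where $\cM^\vee$ is the holonomic dual of $\cM$.
\end{lemma}

\begin{proof}
We argue as in \cite[\S6]{KS96}. Choose a left resolution of $\cM$ by modules $\cD_X\otimes E_k$, where the $E_k$ are vector bundles. It represents $\RHom_{\cD_X}(\cM,\cO^{\rd}_{U,\psi})$ by a complex of nuclear Fr\'echet spaces. The dual complex represents $\Sol^{\md}(\cM^\vee;U,-\psi)[2n]$, which has finite-dimensional cohomology. Hence all differentials have closed range, and the cohomology groups of the two complexes are dual.
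\end{proof}

\section{Proof of the index theorems}\label{s:proofs}

\subsection{The good case}

\begin{proposition}\label{prop:goodcase}
In the setting of \textup{(T3)}, let $(U,\psi)$ be a growth condition on $Y$ with $U\subset Z^\circ$. For $N\gg0$,
\[
\chi^{\md}(V;U,\psi)=\textstyle\sum_km_k\,S_k\cdot\Gamma_N,\qquad
\chi^{\md}(V^\vee;U,\psi)=\sum_km_k\,S_k^a\cdot\Gamma_N .
\]
\end{proposition}

\begin{proof}
The exponents of $V^\vee$ are the $-\varphi_b$, so the two proofs are the same. We give the first one.

Cover $Z^\circ$ by finitely many small sectors $W$. Choose a subordinate definable $C^2$ partition of unity $(\kappa_W)$ on the real blow-up. The forms $d\kappa_W$ are log-bounded. Where two sheets $b$ and $b'$ overlap, $d(\varphi_b-\varphi_{b'})$ is log-bounded by \eqref{eq:sheets}. Along any arc, $\varphi_b-\varphi_{b'}$ is then a Puiseux series with derivative $O(1/t)$, so it is bounded. By curve selection, $\varphi_b-\varphi_{b'}$ is bounded on the overlap.

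On $S=\bigsqcup S_k$, define $g=\sum_W\kappa_W\re\varphi_b$, where $b$ is the sheet over $W$ through the given point. This function is definable and $C^2$. On each sheet, $g-\re\varphi_b$ is bounded, and $\eta=\alpha|_S-dg$ is log-bounded. Proposition~\ref{prop:sector} and inclusion--exclusion give
\[
\chi^{\md}(V;U,\psi)=\textstyle\sum_km_k\,\nu(S_k|_U,\ g-\psi).
\]

Now consider, on $S_k|_U$, the forms
\[
\omega_u=d(g-\psi)+N\,d\log\rho+u\eta\qquad(0\leq u\leq1).
\]
We have $\ind(\omega_1)=S_k\cdot\Gamma_N$, and $\ind(\omega_0)=\nu(S_k|_U,g-\psi)$ by Lemma~\ref{lem:PH}. It remains to see that the zeros of the $\omega_u$ stay in a compact set.

The distance to $D$ is bounded below on $U$ by a constant times a power of $\rho$. Since $\eta$ is log-bounded, the residue of $u\eta$ along any arc is therefore at most $C\ord\rho$ in absolute value, with $C$ independent of the arc and of $N$. Along an arc of zeros with $\ord\rho>0$, this residue would be $-N\ord\rho$. That is impossible for $N>C$.
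\end{proof}

\subsection{Proof of Theorem~\ref{th:weights}}
We prove, for every mixed twistor $\cD$-module $\cT$ and every growth condition, that
\begin{equation}\label{eq:main}
\begin{aligned}
\chi^{\md}(\cM(\cT);U,\psi)&=I(\Sigma(\cT);U,\psi),\\
\chi^{\md}(\cM(\cT)^\vee;U,\psi)&=I(\Sigma(\cT)^a;U,\psi).
\end{aligned}
\end{equation}
All four terms are additive in $\cT$. We argue by induction on the dimension of the support. By (T1), we may assume that $\cT$ is pure with irreducible strict support $Z$. Choose $H$ as in (T3). The kernel and cokernel of $\cT[!H]\to\cT$ are supported in $Z\cap H$, so it is enough to treat $\cT[!H]$.

For $\cT[!H]$, none of the four terms changes when $U$ is replaced with $U\setminus H$. On the right-hand side, this is Proposition~\ref{prop:loc}(1) together with Lemma~\ref{lem:excision}. On the left-hand side, inclusion--exclusion reduces us to small $U$. There it follows from Proposition~\ref{prop:loc}(2), its dual, and \eqref{eq:wshriek}.

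We may thus assume that $U\cap H=\varnothing$. Let $c$ be the codimension of $Z$. By \eqref{eq:wpush},
\[
\chi^{\md}(\cM(\cT);U,\psi)=(-1)^c\,\chi^{\md}(V;U\cap Z^\circ,\psi).
\]
Locally, $\Sigma(\cT)$ is the product of $\sum m_kS_k$ with a fibre of $T^*\C^c$, and such a fibre meets any graph with multiplicity $(-1)^c$. So $\Sigma(\cT)\cdot\Gamma_N$ is $(-1)^c$ times the intersection number of $\sum m_kS_k$ with the graph of the restriction of $d\psi-N\,d\log\rho$ to $U\cap Z^\circ$. Since $\rho$ restricts to a defining function of $U\cap Z^\circ$, Proposition~\ref{prop:goodcase} gives the first line of \eqref{eq:main}. The second line is obtained in the same way.

Summing the first line over the composition factors of $\cM$ gives the moderate formula. By Lemma~\ref{lem:dual} and the second line, $\chi^{\rd}(\cM;U,\psi)=I(\Sigma(\cM)^a;U,-\psi)$. This number is $\Sigma(\cM)\cdot\Gamma_{-N}$, because the antipodal map preserves the orientation of $T^*X$. Compactness was proved in Lemma~\ref{lem:stable}.\qed

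\subsection{Proof of Theorem~\ref{th:index}}
Write $\Sigma=\Sigma(\cM)$ and $r=|\xi|^2$, and take $N_0=C_\Sigma$. Under the geodesic flow, viewed as a map $T^*X\times\R_u\to T^*X$, the form $\alpha$ pulls back to $\alpha+\frac u2\,dr+r\,du$. For $u=-N/(1+r)$, even if $N$ varies, this is
\[
\alpha+d(ur)+\tfrac N2\,d\log(1+r).
\]
The map $\Phi_N$ preserves $r$. It is definable for bounded $N$, since it only involves geodesics of bounded length. So for any arc $\gamma$ and any bounded definable $N(t)$,
\begin{equation}\label{eq:flow}
o(\Phi_N\gamma)=o(\gamma),\qquad \res(\Phi_N\gamma)=\res(\gamma)-N(0)\,o(\gamma).
\end{equation}

The form $\alpha$ vanishes on the support of $\CC(F)$. By \eqref{eq:flow} and \eqref{eq:res}, the intersection of $\Sigma$ with $\Phi_N(\CC(F))$ is proper over $\{N>N_0\}$. The intersection number is therefore defined and independent of $N>N_0$.

Both sides of the first formula are additive in $F$. By triangulation, the sheaves $\C_U$, with $U$ open and subanalytic, generate the $\R$-constructible complexes. We may thus assume that $F=\C_U$ and that $N$ is as large as we wish.

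Choose $\rho$ to be the restriction of a definable $C^2$ function on $X$ which vanishes exactly on $X\setminus U$, and take $\psi=0$. For $s>0$ the graph $\Gamma_s$ of $-s\,d\log\rho$ is closed in $T^*X$. The open embedding theorem \cite[Th.\,4.2]{SV96}, in its subanalytic form (see \cite{DM96}), states that $\CC(\C_U)=\lim_{s\to0^+}\Gamma_s$. Hence the chain
\[
\textstyle\bigcup_{0<s\leq N}\Phi_{N-s}(\Gamma_s)\times\{s\}\ \subset\ T^*X\times[0,N]
\]
is a homology between $\Phi_N(\CC(\C_U))$ and $\Gamma_N$.

Choose $k\geq1$ with $|d\log\rho|=O(\rho^{-k})$. An arc $\gamma$ in this chain is the image of an arc in $\Gamma_{s(t)}$, along which $\ord\rho\geq o(\gamma)/k$. By \eqref{eq:flow},
\[
\res(\gamma)=-s(0)\ord\rho-(N-s(0))\,o(\gamma)\leq-N\,o(\gamma)/k .
\]
The inequality between the two ends also holds on the closure of the chain. For $N>kC_\Sigma$, this closure therefore meets $\Sigma\times[0,N]$ in a compact set. So $\Sigma\cdot\Phi_N(\CC(\C_U))=\Sigma\cdot\Gamma_N$, and Theorem~\ref{th:weights} gives the first formula.

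The same argument applies to $\Sigma^a$. Since $\C_U\wt\cO_X=\cO^{\rd}_{U,0}$, it gives $\chi(\cM,F\wt\cO_X)=\Sigma^a\cdot\Phi_N(\CC(F))$. The antipodal map conjugates $\Phi_N$ into $\Phi_{-N}$, and the second formula follows.\qed

\begin{proof}[Proof of Corollary~\ref{cor:real}]
We have $\Db_{X_\R}\simeq\THom(\mathrm{or}_{X_\R},\cO_X)[n]$ and $\mathcal C^\infty_{X_\R}\simeq\C_{X_\R}\wt\cO_X$ by \cite[Th.\,5.10]{KS96}. The orientation sheaf has the same characteristic cycle as $\C_{X_\R}$, and the antipodal map multiplies this cycle by $(-1)^n$.
\end{proof}

\section{Holonomic modules over the Weyl algebra}\label{s:weyl}

Here $X=\PP^n$, $U=\C^n$, $\psi=|z|^2/2$ and $\rho=(1+|z|^2)^{-1/2}$, so that $\Gamma_N=\Lambda_N$.

\subsection{Proof of Corollary~\ref{cor:weyl}}
The Bargmann transform is $A_n$-linear. It identifies $\cS'(\R^n)$ with the entire functions in $e^\psi\cS'(\C^n)$, and $\cS(\R^n)$ with those in $e^\psi\cS(\C^n)$. These are the entire functions whose product with $e^{-\psi}$ has polynomial growth, respectively rapid decay \cite{Bar67}.

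Conjugation by $e^\psi$ turns $\partial_{\bar z_j}$ into $\partial_{\bar z_j}+z_j/2$. These are $n$ of the $2n$ annihilation operators on $\R^{2n}$. Hermite expansions show that their Koszul complex, on $\cS(\C^n)$ and on $\cS'(\C^n)$, is exact in positive degrees. So the global sections of $\cO^{\md}_{U,\psi}$ and $\cO^{\rd}_{U,\psi}$ are resolutions of $\cS'(\R^n)$ and $\cS(\R^n)$.

The terms of these two complexes are soft, and the equation of the hyperplane at infinity acts invertibly on them. A free resolution of $M$ then identifies the two complexes of the corollary with those of Theorem~\ref{th:weights}.\qed

\subsection{Proof of Theorem~\ref{th:gauss}}
We may assume that $u\neq0$. Write $Bu=v(m)$, where $m\in M$ and $v:M\to B\cS'(\R^n)$ is $A_n$-linear.

Choose a hypersurface $H\subset\C^n$ away from which $M$ is a flat bundle $V$. Enlarging $H$, choose a compactification $(Y,D)$ of $\C^n\setminus H$ on which $V$ is good and which satisfies (T3) for all composition factors of $M$ with full support. The exponents of $V$ are those of these factors. So on a small sector, each exponent $\varphi_i$ comes with a form $\theta_i$ whose graph lies in $\Sigma(M)$ and such that $\theta_i-d\varphi_i$ is log-bounded.

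Fix a finite cover by small sectors, with algebraic local coordinates $y_j$ adapted to $D$. Let $H'\supset H$ be a hypersurface of $\C^n$ containing the zeros and poles of all the $y_j$. Then $|dy_j/y_j|\leq C/\dist(z,H')$, so
\begin{equation}\label{eq:theta}
|\theta_i-d\varphi_i|\leq C/\dist(z,H')
\end{equation}
in the Euclidean norm.

Let $(e_i)$ be the basis of $V$ on a small sector given by \eqref{eq:HT}. Then $v(e_i)=c_ie^{\varphi_i}$ with $c_i\in\C$. The element $m$ is a combination of the $e_i$ with moderate coefficients. Each $e_i$ is such a combination of finitely many elements of $M$, whose images under $v$ are $O((1+|z|)^Ce^\psi)$. Fix $\epsilon>0$, to be chosen below. On the part of the sector where $\dist(z,H')\geq\epsilon$, we obtain
\begin{equation}\label{eq:twosided}
\log|Bu|-C\log(3+|z|)\ \leq\ \max_{c_i\neq0}\re\varphi_i\ \leq\ \psi+C\log(3+|z|).
\end{equation}

Now fix $z_0$ with $Bu(z_0)\neq0$, and set $\ell=\log(3+|z_0|)$. All constants below are independent of $z_0$. Choose $C_1$ such that
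\[
w=\psi+C_1\ell-\log|Bu|\ \geq\ \ell
\]
on the ball of centre $z_0$ and radius $3+|z_0|$. Set $L=w(z_0)^{1/2}$, so that $L^2\geq\ell\geq1$. The theorem follows from the inequality $d(z_0)\leq CL$, which we now prove.

This is clear if $L\geq3+|z_0|$. Otherwise, let $\Omega$ be the ball of centre $z_0$ and radius $L$. Since $\log|Bu|$ is subharmonic, the mean of $w$ over $\Omega$ is at most $3L^2/2$. Hence $w\leq3L^2$ on at least half of the volume of $\Omega$.

We use twice the following fact \cite{YC04}. In a definable family of subsets of positive codimension in a fixed ball, the $\epsilon$-neighbourhoods have volume $O(\epsilon)$, uniformly.

First, choose $\epsilon$ so that the $\epsilon L$-neighbourhood of $H'$ fills at most a quarter of $\Omega$. By \eqref{eq:twosided}, there are a small sector $W$ and an index $i$ such that
\[
E=\{z\in W\cap\Omega:\ \dist(z,H')\geq\epsilon L,\ \ |\re\varphi_i-\psi|\leq CL^2\}
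\]
has volume at least $cL^{2n}$.

Second, the sets $E$ belong to finitely many definable families with parameters $(z_0,L)$. Applying the fact to their rescaled boundaries, we see that $E$ contains a ball of radius $c'L$. Let $z_1$ be its centre.

On this ball, $\re\varphi_i-\psi+|z-z_1|^2/2$ is harmonic and is $O(L^2)$. Its gradient at $z_1$ is therefore $O(L)$. With \eqref{eq:theta}, this gives $|\theta_i(z_1)-\bar z_1|\leq CL$. The point $(z_1,\theta_i(z_1))$ lies on $\Sigma(M)$, and $|z_1-z_0|\leq L$. Hence $d(z_0)\leq CL$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:hypo}]
Properness implies that $d(z)\to\infty$ as $|z|\to\infty$. Since $d$ is semialgebraic, $d(z)\geq|z|^\delta$ at infinity for some $\delta>0$. By Theorem~\ref{th:gauss}, $e^{-\psi}Bu$ has rapid decay, so $u\in\cS(\R^n)$.

On $\Lambda_N$ we have $|\zeta-\bar z|\leq|N|$. So the intersection of $\Sigma(M)$ with $\Lambda_N$ is proper over $N\in\R$, and both indices equal $\Sigma(M)\cdot\Lambda_0$. With our orientations, this is $(-1)^n$ times the degree of $\zeta-\bar z$.
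\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:loc}}\label{app}

Both assertions are local. Let $f$ be an equation of $H$ and let $\iota:X\to X\times\C_t$ be its graph embedding. Let $\mathscr M$ be the $\cR_X$-module of $\cT$, and let $\mathscr N$ be the direct image under $\iota$ of the $\cR_X$-module of $\cT[!H]$. Near a given value $\lambda_0$, we have by construction \cite[\S3.1 and Prop.\,11.2.1]{Moc15}
\[
\mathscr N=\cR\otimes_{V_0\cR}\mathscr V,\qquad \mathscr V=V^{(\lambda_0)}_{<0}(\iota_+\mathscr M).
\]
The module $\mathscr V$ is $V_0\cR$-coherent and has no $t$-torsion. By strict specializability, $\mathscr V/t\mathscr V$ is flat over $\C_\lambda$. It follows that $Q=\mathscr V/(\lambda-\lambda_0)\mathscr V$ has no $t$-torsion.

As a right $V_0\cR$-module, $\cR$ has a free resolution of length one. Its generators are the powers $\tau^k$ of $\tau=\lambda\partial_t$, and its relations are $\tau^{k+1}\cdot t-\tau^k\cdot(\tau t)$. After tensoring with $Q$, the relation map is still injective, as one sees on the top coefficient in $\tau$. Thus
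\begin{equation}\label{eq:fibre}
\mathscr N/(\lambda-\lambda_0)\mathscr N=\cR\otimes_{V_0\cR}Q=\cR\otimes^{\mathbf L}_{V_0\cR}Q .
\end{equation}

\subsection{The fibre at $\lambda=0$}
Here $Q$ is a coherent $\cO_{X\times\C}[\xi,s]$-module, where $s$ is the class of $-t\tau$. Over $t\neq0$, it agrees with the fibre of $\iota_+\mathscr M$. Its cycle there is
\[
\{t=f(x),\ \ \xi=\xi'+s\,df/f,\ \ (x,\xi')\in\Sigma(\cT)\}.
\]
Since $Q$ has no $t$-torsion, its cycle is the closure of this one. That is the cycle $\cL=\cL(\Sigma(\cT),H)$, in its local form with $df/f$.

By \eqref{eq:fibre}, $\mathscr N/\lambda\mathscr N$ is the quotient of $Q[\tau]$ by the non-zero-divisor $s+t\tau$. Its cycle is therefore the divisor of $s+f\tau$ on $\cL\times\C_\tau$. On the other hand, $\mathscr N$ is a direct image under $\iota$, so the same cycle is
\[
\{t=f(x),\ \ \xi=\xi'-\tau\,df,\ \ (x,\xi')\in\Sigma(\cT[!H])\}.
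\]
Intersecting both descriptions with $\tau=0$ gives $\Sigma(\cT[!H])=\cL_0$.

\subsection{The fibre at $\lambda=1$}
Here $Q$ is a coherent $V_0\cD$-submodule of the holonomic module $(\iota_+\cM')(*t)$. So $Q/tQ$ is a holonomic $\cD_X$-module, on which $t\partial_t$ locally has a minimal polynomial \cite{MS89}.

The kernel and cokernel of $\cM'\to\cM'(*H)$ are those of $t$ acting on $\iota_+\cM'$. By \eqref{eq:fibre}, they are the cohomology modules of $(\cD/t\cD)\otimes^{\mathbf L}_{V_0\cD}Q$. Filter $\cD/t\cD$ by the order in $\partial_t$. The graded pieces of the complex are then
\[
Q/tQ\xrightarrow{\ t\partial_t-k\ }Q/tQ\qquad(k\geq0).
\]
Locally, all but finitely many of them are acyclic, and each has class zero. Hence $[\cM']=[\cM'(*H)]$ locally.

Finally, the kernel and cokernel of $\cM'(!H)\to\cM'(*H)$ are those of the nilpotent endomorphism of the unipotent nearby cycles of $\cM'$ along $f$. They have the same class, so $[\cM'(!H)]=[\cM'(*H)]$.\qed

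\end{document}
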